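\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\prob}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cF}{\mathcal{F}}

\begin{document}

\title{The geodesic becomes rigid as soon as its length is atypically large}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider last passage percolation in a planar Poisson environment with general marks and quadratic kinetic energy, a model with no known exact solution. Conditioned on an upper deviation of at most linear size, the rescaled geodesic converges to a Brownian bridge if and only if the probability of the deviation tends to zero, however slowly. The diffusivity of the bridge is the reciprocal of the slope of the rate function, and the overshoot of the passage time is an independent exponential variable. The same holds in every dimension under a doubling condition on the Lyapunov exponents.
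\end{abstract}

\section{Introduction}

The directed landscape \cite{DOV} is the scaling limit of several exactly solvable models of last passage percolation \cite{DV}, and conjecturally of the whole Kardar--Parisi--Zhang class. Its geodesics change character when they are forced to be long. Liu \cite{Liu} deduced from an exact formula that, given that the length is $h\to\infty$, the location of the geodesic at a fixed time is asymptotically Gaussian and of order $h^{-1/4}$. Liu and Wang \cite{LW} conjectured that the whole path converges to a Brownian bridge. Ganguly, Hegde and Zhang \cite{GHZ} proved this using line ensembles, for the directed landscape and for the continuum polymer. For exponential last passage percolation under a deviation of linear size, Basu and Ganguly \cite{BG} had earlier found the transversal exponent $1/2$, which they expected to be universal. The conditional passage times in that model are studied in \cite{BCT,BT}.

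All of these results start from an integrable structure. Without one, the literature known to us concerns large deviation rates \cite{Ag,ABGS}, which see the geodesic only on the macroscopic scale.

The theorems of \cite{Liu,GHZ} describe the very beginning of the upper tail, since the scaling limit is taken before $h\to\infty$. Their counterpart in a microscopic model is therefore a statement about events whose probability tends to zero arbitrarily slowly. In this paper we prove such a statement for a family of models with no known integrable structure, and we show that it identifies exactly when the Brownian bridge appears.

We first define the models. Let $d\ge1$, and let $\nu$ be a nonzero measure on $(0,\infty)$ with $\int e^{\lambda z}\nu(\dd z)<\infty$ for all $\lambda>0$. Let $\omega$ be a Poisson process of points $(x,r,z)\in\R^d\times\R\times(0,\infty)$ with intensity $\dd x\,\dd r\,\nu(\dd z)$. We call $z$ the mark. A path is an absolutely continuous function $\gamma:[s,t]\to\R^d$ with $\|\gamma\|^2:=\int_s^t|\dot\gamma|^2<\infty$, and its length is
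\begin{equation}
\sum_{(x,r,z)\in\omega:\ s<r\le t,\ \gamma(r)=x}z\ -\ \frac12\|\gamma\|^2 .
\end{equation}
For $d=1$ and $\nu=\delta_1$ this is the variational problem of the Burgers equation with Poisson forcing, studied by Bakhtin, Cator and Khanin \cite{BCK}. For $n>0$ let $T_n$ be the largest length of a path on $[0,n]$ which starts and ends at $0$. It is attained by an almost surely unique path $\Pi_n$, the geodesic. Superadditivity allows us to define
\begin{equation}
\mu=\lim_{n\to\infty}\frac{\E T_n}{n},\qquad L_n=T_n-\mu n,\qquad I(v)=-\lim_{n\to\infty}\frac1n\log\prob(L_n\ge vn).
\end{equation}
Below, $\mathbb B$ is a standard Brownian bridge in $\R^d$ on $[0,1]$, and $\mathcal E$ is an independent exponential variable of mean one. Paths converge in the uniform topology.

\begin{thm}[The threshold for rigidity]\label{thm:main}
Let $d=1$. The function $I$ is positive and differentiable on $(0,\infty)$. Let $t_1,t_2,\ldots$ be any real numbers with $\sup_n t_n/n<\infty$, and let $A_n=\{L_n\ge t_n\}$.
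\begin{enumerate}
\item[(i)] Suppose that $\prob(A_n)\to0$. Then $t_n>0$ for large $n$. With $\lambda_n=I'(t_n/n)$, and conditioned on $A_n$,
\begin{equation}\label{eq:main}
\left(\Big(\sqrt{\lambda_n/n}\;\Pi_n(ns)\Big)_{s\in[0,1]},\ \lambda_n(L_n-t_n)\right)\longrightarrow(\mathbb B,\mathcal E)
\end{equation}
in distribution. Moreover, $J_n:=nI(t_n/n)\to\infty$ and $\log\prob(A_n)=-J_n+O(\log J_n)$.
\item[(ii)] Suppose that $\prob(A_n)\not\to0$. Then there are no numbers $s_n>0$ such that $\Pi_n(n\,\cdot)/s_n$, conditioned on $A_n$, converges in distribution to $\mathbb B$.
\end{enumerate}
\end{thm}

\begin{rmk}
The theorem covers all deviations from the scale of typical fluctuations up to the linear scale, and the proof does not need the value of any fluctuation exponent. By \eqref{eq:main}, $\prob(L_n\ge t_n+u/\lambda_n\mid A_n)\to e^{-u}$. So the diffusivity of the geodesic is the reciprocal of the local decay rate of the one-point tail.

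This relation accounts for the constant found in \cite{Liu}. The Tracy--Widom tail $e^{-\frac43h^{3/2}}$ has decay rate $\lambda=2h^{1/2}$, and the kinetic energy in the directed landscape is twice ours. The diffusivity should therefore be $1/(2\lambda)=(2h^{1/4})^{-2}$, as it is.
\end{rmk}

The shear invariance recalled in Section~\ref{sec:tools} and the independence in \eqref{eq:main} give the following version, with general endpoints and with the passage time confined to a short interval.

\begin{cor}
In the setting of Theorem~\ref{thm:main}(i), fix $u>0$ and let $x_n,y_n\in\R$ be arbitrary. Let $\Gamma_n$ be the geodesic from $x_n$ at time $0$ to $y_n$ at time $n$, conditioned to have its length in
\[
\mu n-\frac{(y_n-x_n)^2}{2n}+\left[t_n,\ t_n+u/\lambda_n\right].
\]
Then the process $\sqrt{\lambda_n/n}\,\big(\Gamma_n(ns)-(1-s)x_n-sy_n\big)$, $s\in[0,1]$, converges in distribution to $\mathbb B$.
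\end{cor}

The assumption $d=1$ is used only to verify one property of the Lyapunov exponents
\begin{equation}
\psi(\lambda)=\lim_{n\to\infty}\frac1n\log\E e^{\lambda L_n},\qquad\lambda\ge0 .
\end{equation}

\begin{thm}\label{thm:alld}
The conclusions of Theorem~\ref{thm:main} hold in any dimension $d\ge1$, provided that for some $K<\infty$
\begin{equation}\label{eq:D}
0<\psi(2\lambda)\le K\psi(\lambda)\qquad\text{for all }\lambda\in(0,1].
\end{equation}
\end{thm}

\begin{rmk}
Condition \eqref{eq:D} holds if $\psi(\lambda)$ is comparable to some power of $\lambda$ near $0$, as scaling theory predicts. We prove it only for $d=1$. We also do not treat the length collected by the geodesic up to an intermediate time, which is the second Gaussian variable in \cite{Liu}.
\end{rmk}

\bigskip

In place of an exact formula we use a symmetry: the law of $\omega$ is invariant under time-dependent translations of space. Linear shears are used in \cite{BCK} and in the tightness argument of \cite{GHZ}, and general ones are a main tool in \cite{DEHP}. We show that under the conditioning the geodesic has no distant competitor, so that it follows a shear of the environment almost exactly. Its low modes are then nearly uniform on a ball of high dimension. Both limits in \eqref{eq:main} come from the classical behavior of this uniform distribution.

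Since $\prob(A_n)$ may tend to zero arbitrarily slowly, our estimates cannot lose any factor depending on $n$, not even a logarithm. We therefore work at the correlation length $1/\psi(\lambda_n)$ and prove bounds that are uniform over scales. Several ingredients adapt known ideas.
\begin{itemize}
\item Competitors are excluded by an inequality of van den Berg--Kesten type \cite{BK}, as in the Ornstein--Zernike theory of Campanino and Ioffe \cite{CI}.
\item The lower bound on $\prob(A_n)$ uses a halving argument in the spirit of Burago \cite{Bu}.
\item The uniform bounds combine Kesten's martingale method \cite{Ke}, the variance bound of Newman and Piza \cite{NP}, and record scales as in the work of Basu, Sidoravicius and Sly \cite{BSS} on first passage percolation.
\end{itemize}
We prove all the versions that we need.

\bigskip

Section~\ref{sec:tools} contains the basic inequalities and states the uniform bounds. Section~\ref{sec:proof} proves part (i) of the theorem. The uniform bounds are proved in Section~\ref{sec:scales}, and part (ii) in Section~\ref{sec:converse}.

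\section{The shear identity and the fluctuation scale}\label{sec:tools}

From now on $d$ is arbitrary unless stated otherwise, and times are real numbers. The \emph{weight} $W(\gamma)$ of a path on $[s,t]$ is its length minus $\mu(t-s)$. Let $L(x,s;y,t)$ be the largest weight of a path from $x$ at time $s$ to $y$ at time $t$. Put
\[
Z_n(\lambda)=\E e^{\lambda L_n},\qquad a_n=-\E L_n .
\]
Maximizers are broken lines through finitely many Poisson points. Summing over all such lines, we get for $\lambda>0$ and large $C=C(d,\lambda,\nu)$
\[
\E e^{\lambda T_n}\le e^{Cn}\sum_{j\ge0}\left(\int e^{\lambda z}\nu(\dd z)\int_0^\infty(2\pi s/\lambda)^{d/2}e^{-Cs}\,\dd s\right)^j\le2e^{Cn}.
\]
So $\mu$ and $\psi$ are finite. The function $\psi$ is convex and nonnegative, $\psi(0)=0$, and $\psi(\lambda)/\lambda\to\infty$ because $T_1$ is unbounded. Concatenation of paths shows that $I$ is finite, convex and nondecreasing, and that
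\begin{equation}\label{eq:super}
a_n\ge0,\qquad Z_n(\lambda)\le e^{n\psi(\lambda)},\qquad\prob(L_n\ge vn)\le e^{-nI(v)}.
\end{equation}
Laplace's method applied to $Z_n(\lambda)=\lambda n\int e^{\lambda nv}\prob(L_n\ge vn)\,\dd v$ gives $\psi(\lambda)=\sup_v(\lambda v-I(v))$. By convex duality,
\begin{equation}\label{eq:dual}
I(v)=\max_{\lambda\ge0}\,(\lambda v-\psi(\lambda)),
\end{equation}
and the maximizers are the subgradients of $I$ at $v$.

For $m,b>0$, the map $(x,r,z)\mapsto(x/\sqrt{mb},\,r/m,\,z/b)$ turns our model into one of the same kind with a different $\nu$. In the new model $L_n$ and $\psi(\lambda)$ are replaced by $L_{mn}/b$ and $m\psi(\lambda/b)$. We call this \emph{rescaling by $(m,b)$}. The constants $c,C>0$ in the next lemmas depend only on $d$, so they are unaffected by rescaling.

Let $\cH_n$ be the Hilbert space of paths on $[0,n]$ which start and end at $0$, with $\langle\gamma,\xi\rangle=\int\dot\gamma\cdot\dot\xi$. For a path $\xi$, let $\omega^\xi$ be the image of $\omega$ under $(x,r,z)\mapsto(x+\xi(r),r,z)$. Then $\omega^\xi$ has the law of $\omega$, and we have the shear identity
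\begin{equation}\label{eq:shear}
W_{\omega^\xi}(\gamma+\xi)=W_\omega(\gamma)-\langle\gamma,\xi\rangle-\tfrac12\|\xi\|^2 .
\end{equation}

\begin{lm}\label{lm:gauss}
Let $\lambda>0$, and let $\mathsf p$ be the orthogonal projection on a finite-dimensional subspace $H\subset\cH_n$. Then
\begin{equation}\label{eq:proj}
\E\sup_{\gamma\in\cH_n}e^{\lambda W(\gamma)+\lambda\|\mathsf p\gamma\|^2/4}\le2^{\dim H/2}Z_n(\lambda).
\end{equation}
For $0\le s<t\le n$ and $u>0$,
\begin{equation}\label{eq:osc}
\E\sup\left\{e^{\lambda W(\gamma)}:\ \gamma\in\cH_n,\ \operatorname{diam}\gamma([s,t])\ge u\sqrt{(t-s)/\lambda}\right\}\le Ce^{-cu^2}Z_n(\lambda).
\end{equation}
\end{lm}

\begin{proof}
By \eqref{eq:shear}, $\E\sup_\gamma e^{\lambda W(\gamma)-\lambda\langle\gamma,\xi\rangle}=e^{\lambda\|\xi\|^2/2}Z_n(\lambda)$ for $\xi\in H$. Average over a centered Gaussian $\xi\in H$ with variance $1/(2\lambda)$ in each direction, and move the supremum outside the average. This gives \eqref{eq:proj}.

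If $H$ consists of the paths which are linear on $[0,s']$, $[s',t']$ and $[t',n]$, then $\dim H\le2d$ and $\|\mathsf p\gamma\|^2\ge|\gamma(t')-\gamma(s')|^2/(t'-s')$. A path in \eqref{eq:osc} has, for some $j\ge0$, an increment of size at least $cu2^{-j/4}\sqrt{(t-s)/\lambda}$ over one of the $2^j$ dyadic subintervals of $[s,t]$ of generation $j$. So the left side of \eqref{eq:osc} is at most $Z_n(\lambda)\sum_j2^{j+d}\exp(-c^2u^22^{j/2}/4)$. This suffices for $u\ge1$, and the case $u<1$ is trivial.
\end{proof}

Next we compare passage times between points and between cubes. Define
\[
L^\circ(x,s;y,t)=L(x,s;y,t)+\frac{|y-x|^2}{2(t-s)},\qquad L_r^w=\sup_{x,y\in[-w/2,w/2]^d}L^\circ(x,0;y,r).
\]
By \eqref{eq:shear} with an affine $\xi$, the variable $L^\circ(x,s;y,t)$ has the law of $L_{t-s}$. Likewise, the supremum of $L^\circ$ over any two translates of $[-w/2,w/2]^d$ has the law of $L^w_{t-s}$. In particular,
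\begin{equation}\label{eq:cover}
\E e^{\lambda L_r^{jw}}\le j^{2d}\,\E e^{\lambda L_r^w},\qquad j=1,2,\ldots
\end{equation}
We write $\succeq$ for stochastic domination.

\begin{lm}\label{lm:cut}
Let $\lambda,w>0$.
\begin{enumerate}
\item[(a)] If $0<u\le r$, then $L_{r+2u}\succeq L^w_r+L_u'+L_u''-2dw^2/u$, where the terms are independent and $L'_u,L''_u$ are copies of $L_u$. Consequently
\[
\E e^{\lambda L^w_r}\le Z_{r+2u}(\lambda)\,e^{2\lambda a_u+2d\lambda w^2/u}.
\]
\item[(b)] Cut $\Pi_n$ into consecutive pieces of deterministic durations $r_1,\ldots,r_q$, with weights $W_1,\ldots,W_q$. If $\Phi:\R^q\to\R$ increases with slope at least $\lambda$ in each variable, then
\[
\E e^{\Phi(W_1,\ldots,W_q)}\le\E e^{\Phi(X_1,\ldots,X_q)}\prod_{i=1}^qC\Big(1+\frac{r_i}{\lambda w^2}\Big)^{d/2},
\]
where the $X_i$ are independent and $X_i$ has the law of $L^w_{r_i}$.
\item[(c)] If $0<u\le n/3$, then $Z_n(\lambda)\ge c(u/n)^{d/2}\exp\big((n-2u)\psi(\lambda)-2\lambda a_u\big)$.
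\end{enumerate}
\end{lm}

\begin{proof}
(a) Choose $x,y$ in the cube which nearly maximize $L^\circ(x,u;y,u+r)$, using only the environment in the time interval $(u,u+r]$. Join them to $0$ at times $0$ and $r+2u$. Given the middle environment, the values of $L^\circ$ for the two connections are independent copies of $L_u$. The three quadratic corrections add up to at most $2dw^2/u$. The second claim follows from Jensen's inequality.

(b) Tile $\R^d$ by cubes of side $w$. Fix the cubes which contain the endpoints of the pieces, and let $wj_i$, $j_i\in\Z^d$, be the successive displacements of their centers. Then $W_i\le X_i-w^2(|j_i|-\sqrt d)_+^2/(2r_i)$, where $X_i$ is the supremum of $L^\circ$ over the $i$-th pair of cubes. Insert this in $\Phi$ and sum over $j_1,\ldots,j_q$.

(c) Use (b) with $\Phi(x)=\lambda\sum x_i$, all durations equal to $r=n-2u$, and $w^2=u/\lambda$. Letting $q\to\infty$ gives $e^{r\psi(\lambda)}\le C(n/u)^{d/2}\,\E e^{\lambda L^w_r}$. Now apply (a).
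\end{proof}

\begin{lm}\label{lm:BK}
Let $U$ be the supremum of $W(\gamma)+W(\gamma')$ over pairs of paths $\gamma,\gamma':[0,r]\to[-w/2,w/2]^d$ which never meet. Then $\E e^{\lambda U}\le(\E e^{\lambda L^w_r})^2$ for $\lambda>0$.
\end{lm}

\begin{proof}
Take a Poisson process of twice the intensity in $[-w/2,w/2]^d\times(0,r]$, and label its finitely many points $1$ or $2$ by fair coins. A \emph{shared} point is available to both paths if its label is $1$, and to neither otherwise. A \emph{split} point with label $i$ is available only to the $i$-th path. Let $S$ be the largest total weight of two paths in the cube when only available marks count and no mark counts twice. If all points are shared, then $S\succeq U$. If all are split, then $S$ is at most a sum of two independent copies of $L^w_r$.

It remains to see that changing one point from shared to split does not decrease the mean of $e^{\lambda S}$. Condition on everything except its label. Let $F_0$ be the value of $e^{\lambda S}$ without this point, and let $F_i\ge F_0$ be the value when it is available only to the $i$-th path. The mean changes from $\frac12(\max(F_1,F_2)+F_0)$ to $\frac12(F_1+F_2)$, which is at least as large.
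\end{proof}

We measure the upper and lower fluctuations of $L_n$ by the positive numbers $\sigma_n$ and $\beta_n$ defined by
\[
n\psi(1/\sigma_n)=1,\qquad\beta_n=\inf\left\{b>0:\ \E e^{-L_r/b}\le e\ \text{ for all }r\le n\right\},
\]
and we put $b_n=\max(\sigma_n,\beta_n)$. All three are nondecreasing in $n$. Convexity, concatenation and the bound $L_r\ge-\mu r$ give
\begin{equation}\label{eq:elem}
\sigma_{jn}\le j\sigma_n,\quad\beta_{jn}\le j\beta_n\quad(j=1,2,\ldots),\qquad a_n\le\beta_n\le\mu n,\qquad\E e^{\pm L_n/b_n}\le e .
\end{equation}
Applying \eqref{eq:osc} with $\lambda=1/b_n$ on the event $\{L_n\ge-ub_n\}$, we also get
\begin{equation}\label{eq:trans}
\prob\big(\|\Pi_n\|_\infty\ge u\sqrt{nb_n}\big)\le Ce^{-u}.
\end{equation}

The following uniform bounds are proved in Section~\ref{sec:scales}. Note that \eqref{eq:D} extends by continuity to any interval $(0,\lambda_0]$, with a larger $K$.

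\begin{prop}\label{prop:scale}
Assume \eqref{eq:D} and let $n_0>0$. There are $\epsilon>0$ and $C<\infty$, depending on $d$, $\nu$ and $n_0$, such that
\begin{enumerate}
\item[(a)] $C^{-1}(n/r)^\epsilon\le\sigma_n/\sigma_r\le C(n/r)^{2/3}$ for $n\ge r\ge n_0$;
\item[(b)] $\beta_n\le C\sigma_n$ for $n\ge n_0$;
\item[(c)] $\inf_{n\ge n_0}\prob(L_n\ge u\sigma_n)>0$ for every $u>0$.
\end{enumerate}
\end{prop}

\begin{prop}\label{prop:plane}
If $d=1$, then \eqref{eq:D} holds.
\end{prop}

In Sections~\ref{sec:proof} and~\ref{sec:converse} we assume only \eqref{eq:D}. This proves Theorems~\ref{thm:main} and~\ref{thm:alld} together.

\section{Proof of Theorem~\ref{thm:main}(i)}\label{sec:proof}

Suppose that $\prob(A_n)\to0$. Then $t_n/\sigma_n\to\infty$ by Proposition~\ref{prop:scale}(c), and \eqref{eq:dual} gives
\begin{equation}\label{eq:Jn}
J_n=nI(t_n/n)\ge t_n/\sigma_n-1\to\infty .
\end{equation}
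Let $\lambda_n$ be any maximizer in \eqref{eq:dual} for $v=t_n/n$. We prove (i) with this choice, which also settles the claims about $I$. Indeed, $\sigma_n=o(n)$, so the inequality in \eqref{eq:Jn} shows that $I(v)>0$ for $v>0$. Thus (i) applies to $t_n=vn$. Two different maximizers cannot both satisfy \eqref{eq:main}, so $I$ is differentiable at $v$.

The numbers $\lambda_n$ are bounded because $\psi$ is superlinear, and they are positive for large $n$. Rescale the $n$-th problem by $(1/\psi(\lambda_n),1/\lambda_n)$, and put
\[
k=n\psi(\lambda_n),\qquad t=\lambda_nt_n,\qquad v=t/k .
\]
For the rest of this section all notation refers to the rescaled model, and constants do not depend on the original $n$. By \eqref{eq:D} and Proposition~\ref{prop:scale},
\begin{equation}\label{eq:reg}
\psi(1)=1,\qquad\psi(2)\le C,\qquad\psi(1/2)\le1/2-c,\qquad\beta_1\le C,\qquad\prob(L_1\ge u)\ge c(u)>0 .
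\end{equation}
To check the third bound, fix $M\ge2$ with $\sigma_M\le M/2$, using Proposition~\ref{prop:scale}(a). Since $\psi(\lambda)/\lambda$ is nondecreasing, $\psi(1/M)\le1/(2M)$. Convexity on $[1/M,1]$ then gives $\psi(1/2)\le1/2-1/(4M)$.

Now $v$ is a subgradient of $\psi$ at $1$. Hence $1+2c\le v\le C$ and $I(v)=v-1$. It follows that $J_n=t-k$ is comparable to $k$, and so $k\to\infty$. Write
\[
L=L_k,\qquad\Pi=\Pi_k,\qquad A=\{L\ge t\},\qquad\hat\gamma(s)=\gamma(ks)/\sqrt k\quad(\gamma\in\cH_k).
\]
We have to show that $(\hat\Pi,L-t)\to(\mathbb B,\mathcal E)$ under $\prob(\cdot\mid A)$.

Let $N=\lfloor k^{1/20}\rfloor$. Let $H\subset\cH_k$ consist of the paths which are linear between consecutive multiples of $k/N$, and write $2\kappa=d(N-1)$ for its dimension. The projection $\mathsf p$ on $H$ is linear interpolation. The proof rests on two lemmas.

\begin{lm}\label{lm:lower}
For large $k$ we have $k^{-C}e^{k-t}\le\prob(A)\le e^{k-t}$.
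\end{lm}

\begin{lm}\label{lm:rigid}
Let $\cG$ be the event that
\begin{enumerate}
\item[(G1)] $W(\gamma)+\|\mathsf p\gamma\|^2/4\le t+N^2$ for all $\gamma\in\cH_k$, and
\item[(G2)] $\|\gamma-\gamma'\|_\infty\le2N^3$ for all $\gamma,\gamma'\in\cH_k$ of weight at least $t-120N^2$.
\end{enumerate}
Then $\prob(\cG^c)\le e^{-N}e^{k-t}$ for large $k$.
\end{lm}

We postpone their proofs and deduce the theorem. Lemma~\ref{lm:lower} is the asserted estimate for $\log\prob(A_n)$. The two lemmas together show that $B=A\cap\cG$ satisfies $\prob(B\mid A)\to1$. Put
\[
Y=\mathsf p\Pi,\qquad\rho=L-t+\tfrac12\|Y\|^2 .
\]
Apply \eqref{eq:osc} with $\lambda=1$ and $u=N^{1/4}$ to each of the $N$ interpolation intervals. This gives
\[
\prob\big(A,\ \|\hat\Pi-\hat Y\|_\infty\ge N^{-1/4}\big)\le CNe^{-c\sqrt N}e^{k-t}=o(\prob(A)).
\]
So it is enough to find the conditional limit of $(\hat Y,L-t)$.

\medskip\noindent\emph{Step 1: the geodesic follows a shear.} Let $\omega\in B$. By (G1), $\|Y\|\le2N$ and $0\le\rho\le2N^2$. Let $\xi\in H$ with $\|\xi\|\le5N$. By \eqref{eq:shear}, a geodesic of $\omega^\xi$ has the form $\gamma+\xi$, where $\gamma$ maximizes $W(\gamma)-\langle\mathsf p\gamma,\xi\rangle$. Comparing $\gamma$ with $\Pi$ and using (G1), we get
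\[
t-10N^2\le W(\gamma)+5N\|\mathsf p\gamma\|\le t+N^2-\tfrac14\|\mathsf p\gamma\|^2+5N\|\mathsf p\gamma\| .
\]
Hence $\|\mathsf p\gamma\|\le22N$ and $W(\gamma)\ge t-120N^2$. Now (G2) gives $\|\mathsf p\gamma-Y\|\le4N^4/\sqrt k\le4N^{-6}$. For large $k$ it follows that
\begin{equation}\label{eq:response}
\begin{gathered}
\|Y(\omega^\xi)-Y-\xi\|\le N^{-4},\qquad|\rho(\omega^\xi)-\rho|\le N^{-4},\\
0\le L(\omega^\xi)-t-\left(\rho-\tfrac12\|Y+\xi\|^2\right)\le N^{-4}.
\end{gathered}
\end{equation}
Here and below, quantities without an argument are evaluated at $\omega$.

\medskip\noindent\emph{Step 2: an averaging inequality.} Let $V(x)=(2\pi x)^\kappa/\Gamma(\kappa+1)$ be the volume of the ball $\{y\in H:\|y\|^2/2\le x\}$. We claim that every measurable function $F\ge0$ of the environment satisfies
\begin{equation}\label{eq:master}
\E\left[\frac{\one_B}{V(\rho+1/N)}\int_{y\in H,\ \|y\|\le3N}F(\omega^{y-Y})\,\dd y\right]\le\E F .
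\end{equation}
Let $\Psi(\omega,\xi)=\one_B\one\{\|Y+\xi\|\le3N\}/V(\rho+1/N)$. Since every shear preserves the law of $\omega$, the left side of \eqref{eq:master} equals
\[
\E\int_H\Psi(\omega,\xi)F(\omega^\xi)\,\dd\xi=\E\left[F(\omega)\int_H\Psi(\omega^\xi,-\xi)\,\dd\xi\right].
\]
Suppose that $\Psi(\omega^\xi,-\xi)\ne0$. Then $\omega'=\omega^\xi$ lies in $B$ and $\|\xi\|\le5N$, so \eqref{eq:response} applies to $\omega'$ and the shear $-\xi$. As $\|Y(\omega')\|\le2N$ and $\|Y(\omega')\|^2/2\le\rho(\omega')$, we obtain
\[
\tfrac12\|Y+\xi\|^2\le\rho+\frac1{2N}\le\rho(\omega')+\frac1N .
\]
Thus the last integrand is supported on a ball of volume $V(\rho+\frac1{2N})$, and it is bounded by the reciprocal of this volume. This proves \eqref{eq:master}.

\medskip\noindent\emph{Step 3: the radius of the ball.} Take $F=e^{L-t}$, so that $\E F\le e^{k-t}\le k^C\prob(A)$. By \eqref{eq:response}, the integral in \eqref{eq:master} is at least
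\[
e^\rho\int_{\|y\|\le3N}e^{-\|y\|^2/2}\,\dd y\ge\tfrac12e^\rho(2\pi)^\kappa .
\]
Put $x=(\rho+1/N)/\kappa$. Since $\Gamma(\kappa+1)\ge(\kappa/e)^\kappa$, we find
\[
\E\left[\one_B\,e^{\kappa(x-1-\log x)}\ \middle|\ A\right]\le Ck^C .
\]
The function $x-1-\log x$ is convex and nonnegative and vanishes only at $1$, and $\kappa/\log k\to\infty$. Therefore
\begin{equation}\label{eq:radius}
\rho/\kappa\to1\quad\text{in probability under }\prob(\cdot\mid A).
\end{equation}

\medskip\noindent\emph{Step 4: the limit.} Let $f:C([0,1];\R^d)\times\R\to[0,1]$ be Lipschitz, and take $F=\one_Af(\hat Y,L-t)$ in \eqref{eq:master}. Restrict the integral to the smaller ball $\|y\|^2/2\le\rho$. On this ball $\omega^{y-Y}\in A$ by \eqref{eq:response}. Using \eqref{eq:response} again and $\|\hat y\|_\infty\le\|y\|$, we get
\begin{equation}\label{eq:ball}
\E\big[f(\hat Y,L-t)\mid A\big]\ge\E\left[\frac{\one_B}{V(\rho+1/N)}\int_{\|y\|^2/2\le\rho}f\big(\hat y,\rho-\tfrac12\|y\|^2\big)\,\dd y\ \middle|\ A\right]-o(1).
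\end{equation}
If $\rho/\kappa\to1$, then $V(\rho)/V(\rho+1/N)\to1$. A uniform point of the ball can be written as
\[
y=\sqrt{2\rho}\;e^{-\mathcal E/(2\kappa)}\,G/\|G\|,
\]
where $G$ is a standard Gaussian vector in $H$ independent of $\mathcal E$. We may take $\hat G$ to be the linear interpolation of $\mathbb B$ at the multiples of $1/N$. Since $\|G\|^2/(2\kappa)\to1$ in probability,
\[
\hat y\to\mathbb B,\qquad\rho-\tfrac12\|y\|^2=\rho\big(1-e^{-\mathcal E/\kappa}\big)\to\mathcal E
\]
in probability whenever $\rho/\kappa\to1$. By \eqref{eq:radius}, the right side of \eqref{eq:ball} tends to $\E f(\mathbb B,\mathcal E)$. The same bound for $1-f$ gives the opposite inequality, and \eqref{eq:main} follows.

\subsection{Proof of Lemma~\ref{lm:lower}}

The upper bound is \eqref{eq:super}. For the lower bound, let $\phi(x)=x-|x|/4$ and
\[
F_r=e^{rI(v)}\,\E e^{\phi(L_r-vr)} .
\]
We first show that
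\begin{equation}\label{eq:halving}
F_{2r}\le r^CF_r^2,\qquad r\ge4 .
\end{equation}
Call the weight of a piece of $\Pi_{2r}$ minus $v$ times its duration the \emph{excess} of the piece. Let $x=L_{2r}-2vr$ be the total excess, and let $\Delta(s)$ be the excess of the piece on $[s,s+r]$. Put $h=r/\lfloor r\rfloor\in[1,2]$. Since $\Delta(0)+\Delta(r)=x$, there is an $s\in\{0,h,\ldots,r-h\}$ such that $x/2$ lies between $\Delta(s)$ and $\Delta(s+h)$.

Cut the geodesic at the times $s$, $s+h$, $s+r$ and $s+r+h$, and let $x_1,\ldots,x_5$ be the excesses of the five pieces. Then $x/2$ lies between $x_2+x_3$ and $x_3+x_4$. Hence it also lies between $x_1+x_5+x_4$ and $x_1+x_5+x_2$. So both $x_3$ and $x_1+x_5$ are within $|x_2|+|x_4|$ of $x/2$. With $\chi(y)=y+|y|/2$, this gives
\[
\phi(x)\le\phi(x_3)+\phi(x_1+x_5)+\chi(x_2)+\chi(x_4).
\]
The right side has slope at least $1/2$ in each variable. Sum over the possible values of $s$ and apply Lemma~\ref{lm:cut}(b) with $w=1$ to obtain
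\begin{equation}\label{eq:five}
\E e^{\phi(x)}\le r^C\max_s\ \E e^{\phi(X_3)}\ \E e^{\phi(X_1+X_5)}\ \big(\E e^{\chi(X_2)}\big)^2 .
\end{equation}
Here the $X_i$ are independent, $X_i$ has the law of $L^1_{r_i}-vr_i$ where $r_i$ is the duration of the $i$-th piece, and $X_i=0$ if $r_i=0$.

The last factor in \eqref{eq:five} is bounded, by $\chi(y)\le2y^+$, Lemma~\ref{lm:cut}(a) and \eqref{eq:reg}. Next, $r_3=r_1+r_5=r-h$. Lemma~\ref{lm:cut}(a) with $u=h/2$ gives $L_r-vr\succeq X_3+\zeta$, where $\zeta$ is independent of $X_3$ and $\E\zeta^-\le C$. The same holds with $X_1+X_5$ in place of $X_3$: if both pieces are present, use $u=h/4$ for each and concatenate. Since $\phi$ is increasing and Lipschitz, Jensen's inequality bounds each of the first two expectations on the right of \eqref{eq:five} by $C\,\E e^{\phi(L_r-vr)}$. This proves \eqref{eq:halving}.

Iterating \eqref{eq:halving} gives $\log F_r\ge2^{-j}\log F_{2^jr}-C\log(2r)$ for all $j$. In each fixed model, $F_R\ge e^{RI(v)}\prob(L_R\ge vR)=e^{o(R)}$ as $R\to\infty$, by the definition of $I$. Letting $j\to\infty$, we conclude that $F_r\ge r^{-C_1}$ for all $r\ge4$, with a uniform constant $C_1$.

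By \eqref{eq:super}, $e^{rI(v)}\,\E e^{L_r-vr}\le1$. So the event $\{|L_r-vr|>C_2\log r\}$ contributes at most $r^{-C_2/4}$ to $F_r$. With $C_2=4C_1+4$ we deduce
\[
\prob(L_r\ge vr-C_2\log r)\ge\tfrac12r^{-C_1-C_2}e^{-rI(v)} .
\]
Finally let $q=\lceil C_2\log k\rceil$ and $r=k-q$. After such a path, concatenate $q$ pieces of duration one, each of weight at least $v+1$. By \eqref{eq:reg} these pieces exist with probability at least $c^q\ge k^{-C}$. The total weight is at least $vk=t$, and $rI(v)\le t-k$. This proves the lemma.

\subsection{Proof of Lemma~\ref{lm:rigid}}

By \eqref{eq:proj} and Markov's inequality, (G1) fails with probability at most $2^\kappa e^{-N^2}e^{k-t}$.

Call a path of $\cH_k$ \emph{heavy} if its weight is at least $t-120N^2$. Divide $[0,k]$ into closed intervals of equal length $\ell\in[N^3,2N^3]$. By \eqref{eq:osc}, outside an event of probability at most
\[
Cke^{-cN^3+120N^2}e^{k-t},
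\]
every heavy path has diameter less than $N^3$ on every interval. Suppose that this is the case. Then heavy paths stay in $[-k,k]^d$, and two heavy paths which meet in every interval are within distance $2N^3$.

So if (G2) fails, two heavy paths do not meet on some interval $[s,s+\ell]$, which is neither the first nor the last. Averaging their weights gives
\[
t-120N^2\le X+\tfrac12U+X' .
\]
Here $X,U,X'$ are independent, $X$ and $X'$ have the laws of $L^{2k}_s$ and $L^{2k}_{k-s-\ell}$, and $U$ is as in Lemma~\ref{lm:BK} with $r=\ell$ and $w=2k$. By \eqref{eq:cover} and Lemma~\ref{lm:cut}(a),
\[
\E e^{\lambda L^{2k}_r}\le Ck^{2d}e^{r\psi(\lambda)},\qquad r\ge1,\quad\lambda\in\{1/2,1\}.
\]
Using Lemma~\ref{lm:BK} and summing over $s$, we bound the probability of this case by
\[
Ck^{8d+1}\exp\big(-\ell(1-2\psi(1/2))+120N^2\big)\,e^{k-t}.
\]
By \eqref{eq:reg}, $\ell(1-2\psi(1/2))\ge cN^3$. Adding the three bounds proves the lemma.

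\section{Proof of Propositions~\ref{prop:scale} and~\ref{prop:plane}}\label{sec:scales}

We use three lemmas, whose constants do not depend on $\nu$.

\begin{lm}\label{lm:A}
For $\epsilon\in(0,1]$ and $K\ge1$ there is a constant $\Lambda=\Lambda(d,\epsilon,K)\ge1$ with the following property. If $\beta_r\le K(r/m)^\epsilon\beta_m$ for all $r\in(0,m]$, then $\beta_m\le\Lambda\sigma_m$.
\end{lm}

\begin{lm}\label{lm:B}
There is a constant $C=C(d)$ such that $\sigma_n\le C(n/r)^{2/3}b_r$ for all $n\ge r>0$.
\end{lm}

\begin{lm}\label{lm:C}
Let $d=1$. Suppose that $b_m\le\Lambda\sigma_m$ and $m\psi(2\Lambda/b_m)\le K$. Then $b_{Nm}\ge cN^{1/5}b_m$ for all positive integers $N$, where $c=c(\Lambda,K)>0$.
\end{lm}

We derive the propositions first and prove the lemmas afterwards.

\begin{proof}[Proof of Proposition~\ref{prop:scale}]
Let $K\ge2$ be a doubling constant for $\psi$ on $(0,1/\sigma_{n_0}]$. Iteration gives
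\[
\frac nr=\frac{\psi(1/\sigma_r)}{\psi(1/\sigma_n)}\le K\Big(\frac{\sigma_n}{\sigma_r}\Big)^{\log_2K}.
\]
This is the lower bound in (a), with $\epsilon=1/\log_2K\le1$.

For (b), note that $\beta_r/r^\epsilon$ is bounded on $(0,n]$ by \eqref{eq:elem}. Choose $m\in(0,n]$ where it is at least half of its supremum. Then $\beta_n\le2(n/m)^\epsilon\beta_m$, and Lemma~\ref{lm:A} gives $\beta_m\le\Lambda\sigma_m$. If $m\ge n_0$, the lower bound in (a) yields $\beta_n\le C\sigma_n$. If $m<n_0$, then $\beta_n\le2\mu n_0^{1-\epsilon}n^\epsilon\le C\sigma_n$. The upper bound in (a) now follows from Lemma~\ref{lm:B}.

For (c), let $k$ be a large constant, $n\ge kn_0$, $m=n/k$ and $\lambda=1/\sigma_m$. Lemma~\ref{lm:cut}(c) with $u=m$, together with (b), gives $Z_n(\lambda)\ge ck^{-d/2}e^k\ge2e^{k/2}$. Also $Z_n(2\lambda)\le e^{Kk}$. By the Paley--Zygmund inequality,
\[
\prob(L_n\ge k\sigma_m/2)\ge e^{-Kk}.
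\]
By (a), $k\sigma_m/2\ge ck^{1/3}\sigma_n$, which exceeds any given multiple of $\sigma_n$ if $k$ is large. For $n_0\le n\le kn_0$, use that $L_n\ge T_{n_0}-\mu kn_0$ and that $T_{n_0}$ is unbounded.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:plane}]
Call $m\in\{1,2,4,\ldots\}$ a \emph{record} if $b_m/m^{1/6}\ge b_r/r^{1/6}$ for all $r\in\{1,2,4,\ldots,m\}$. At a record,
\[
b_r\le2(r/m)^{1/6}b_m\quad(1\le r\le m),\qquad\beta_r\le\mu r\le\frac\mu{b_1}(r/m)^{1/6}b_m\quad(r\le1).
\]
Either $b_m=\sigma_m$, or $b_m=\beta_m$ and Lemma~\ref{lm:A} applies. So there is one constant $\Lambda\ge1$ with $b_m\le\Lambda\sigma_m$ at all records.

We check the other hypothesis of Lemma~\ref{lm:C}. Put $r=m(4\Lambda)^{-6}$. If $r\ge1$, then $\sigma_r\le b_m/(2\Lambda)$, so $m\psi(2\Lambda/b_m)\le m/r=(4\Lambda)^6$. If $r<1$, then $m\psi(2\Lambda/b_m)\le(4\Lambda)^6\psi(2\Lambda/b_1)$. Thus Lemma~\ref{lm:C} applies at all records with the same $c$.

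Fix a power of two $N$ with $cN^{1/5}>N^{1/6}$. Then every record $m$ is followed by another one in $(m,Nm]$. Since $1$ is a record, for every $n\ge1$ there is a record $m\in[n,Nn]$. For $1\le r\le n$ we obtain
\[
\sigma_r\le2(r/m)^{1/6}\Lambda\sigma_m\le2\Lambda N(r/n)^{1/6}\sigma_n .
\]
In particular $\sigma_n\to\infty$, so $\psi>0$ on $(0,\infty)$. For small $\lambda$ take $n=1/\psi(\lambda)$ and $r=1/\psi(2\lambda)$. Then $\sigma_r=\sigma_n/2$, and we get $\psi(2\lambda)\le(4\Lambda N)^6\psi(\lambda)$. By continuity, \eqref{eq:D} holds on all of $(0,1]$.
\end{proof}

\subsection{Proof of Lemma~\ref{lm:A}}

Suppose that the lemma is false. After rescaling by $(m,\beta_m)$ we have a sequence of models with
\[
\beta_1=1,\qquad\beta_r\le Kr^\epsilon\quad(r\le1),\qquad\sigma_1\to0 .
\]
By convexity, $\psi(\lambda)\to0$ for every fixed $\lambda$. Limits below are taken along this sequence.

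Since $\beta_1>1/2$, each model has an $r\le1$ with $\E e^{-2L_r}>e$. Then $\beta_r\ge1/2$, so $r\ge r_0:=(2K)^{-1/\epsilon}$. Cutting $[0,r]$ into $\lceil(4K)^{1/\epsilon}\rceil$ equal pieces shows that $\E e^{-4L_r}$ is bounded. By the Cauchy--Schwarz inequality, $\prob(L_r\le-1/4)\ge2\delta$ for some fixed $\delta>0$.

Fix $u\le r_0/3$ so small that $\prob(L_u\le-1/32)\le\exp(1-1/(32Ku^\epsilon))\le\delta/2$. Then fix $w$ with $2dw^2/u\le1/16$. Put $s=r-2u$ and $X=L^w_s$. Lemma~\ref{lm:cut}(a) gives
\begin{equation}\label{eq:Xlow}
\prob(X\le-1/8)\ge\delta .
\end{equation}
On the other hand, let $0<\lambda<\lambda'$, $u'\le u$, and let $j$ be a positive integer. Jensen's inequality, \eqref{eq:cover} and Lemma~\ref{lm:cut}(a) give
\[
\E e^{\lambda X}\le\big(j^{2d}e^{\psi(\lambda')}\big)^{\lambda/\lambda'}\exp\Big(2\lambda K(u')^\epsilon+\frac{2d\lambda w^2}{j^2u'}\Big).
\]
Pass to the limit along the sequence, and then let $\lambda'\to\infty$, $j\to\infty$ and $u'\to0$, in this order. We find $\limsup\E e^{\lambda X}\le1$ for every $\lambda>0$. Hence $X^+\to0$ in probability, and $\E e^{\lambda X^+}\to1$ by uniform integrability. Together with \eqref{eq:Xlow} this shows
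\[
\limsup\E e^{\lambda X}\le1-\delta/2\qquad\text{for every }\lambda\ge8 .
\]

Now let $N$ be a large integer and $\lambda=C_1N/w^2$. If $C_1=C_1(d)$ is large, then by \eqref{eq:osc} at least half of $Z_{Ns}(\lambda)$ comes from the event that the geodesic stays in $[-w/2,w/2]^d$. On this event $L_{Ns}$ is at most a sum of $N$ independent copies of $X$. Therefore
\[
\limsup Z_{Ns}(\lambda)\le2(1-\delta/2)^N .
\]
But Lemma~\ref{lm:cut}(c), with $\lambda^{-1/\epsilon}$ in place of $u$, gives $Z_{Ns}(\lambda)\ge ce^{-2K}(\lambda^{1/\epsilon}N)^{-d/2}$ in every model of the sequence. This decays only like a power of $N$, a contradiction for large $N$.

\subsection{Proof of Lemma~\ref{lm:B}}

After rescaling we may assume $r=b_1=1$. It is enough to prove $\psi(\eta)\le C\eta^{3/2}$ for $\eta\in(0,1]$. By monotonicity we may take $\eta=N^{-1/2}$ with $N$ a large integer.

Let $L^*$ be the largest weight of a path in $\cH_N$ which lies in $[-N,N]^d$ at all integer times. Then $\E L^*\le0$, and \eqref{eq:osc} gives $Z_N(\eta)\le2\,\E e^{\eta L^*}$.

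Resample the environment in the time interval $(j-1,j]$, and denote the new quantities by a tilde. Let $x,y$ be the positions at times $j-1,j$ of a nearly optimal path for $L^*$. Up to an arbitrarily small error,
\[
L^*-\tilde L^*\le L^\circ(x,j-1;y,j)-\tilde L^\circ(x,j-1;y,j).
\]
The first term on the right is bounded by a copy of $L_1^{2N}$ which depends only on the original environment in $(j-1,j]$. Given the original environment, the second has the law of $L_1$. By symmetry, \eqref{eq:cover} and Lemma~\ref{lm:cut}(a), the mean of $e^{|L^*-\tilde L^*|}$ given the environment outside $(j-1,j]$ is at most $CN^{2d}=:e^\theta$.

Let $\cF_j$ be generated by the environment up to time $j$, and let $\Delta_j=\E[L^*\mid\cF_j]-\E[L^*\mid\cF_{j-1}]$. Jensen's inequality gives $\E[e^{|\Delta_j|/\theta}\mid\cF_{j-1}]\le e$. Since $\eta\theta\le1$, expanding the exponential yields $\E[e^{\eta\Delta_j}\mid\cF_{j-1}]\le1+e\eta^2\theta^2$. Hence $Z_N(\eta)\le2\exp(C\log^2N)$. Comparing this with Lemma~\ref{lm:cut}(c) for $u=1$, we obtain
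\[
\psi(\eta)\le\frac{C\log^2N}{N}\le C\eta^{3/2}.
\]

\subsection{Proof of Lemma~\ref{lm:C}}

After rescaling we have $m=b_1=1$, $\psi(\Lambda)\ge1$ and $\psi(2\Lambda)\le K$. Constants depend on $\Lambda$ and $K$, and we may assume that $N$ is large. We will bound the variance of a passage time from below.

By Lemma~\ref{lm:cut}(c) there is a constant integer $\ell$ with $Z_\ell(\Lambda)\ge2e^{10\Lambda}$. The Paley--Zygmund inequality gives $\prob(L_\ell\ge10)\ge e^{-K\ell}$. For integers $i,j$, let $E_{i,j}$ be the event that some path from $i$ at time $j+1$ to $i$ at time $j+1+\ell$ stays within distance $R$ of $i$ and has weight at least $10$. By \eqref{eq:trans} we can fix a constant $R$ so that $p:=\prob(E_{i,j})\ge e^{-K\ell}/2$. Each $E_{i,j}$ is an increasing event which depends on a box of bounded size.

Put $\ell'=\ell+2$ and $q=\lfloor N/\ell'\rfloor$. If $\E L_{n+\ell'}-\E L_n>1$ for all $n=N,N+\ell',\ldots,N+(q-1)\ell'$, then $b_N\ge a_N\ge q$ and we are done. So fix an integer $n\in[N,2N-\ell']$ with
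\begin{equation}\label{eq:flat}
\E L_{n+\ell'}-\E L_n\le1,
\end{equation}
and write $L=L_{n+\ell'}$. By \eqref{eq:trans} there is an integer $w\le C\sqrt{Nb_N}$ with $\prob(\|\Pi_n\|_\infty>w)\le1/(7+\ell')$.

Fix $j\in\{1,\ldots,n-1\}$, and let $\cF$ be generated by the environment outside the time interval $(j,j+\ell']$. Let
\[
M=\max_x\big(L(0,0;x,j)+L(x,j+\ell';0,n+\ell')\big),
\]
and let $X$ be the maximizer. Deleting this time interval shows that $(M,X)$ has the law of $(L_n,\Pi_n(j))$. Put $D=\E[L\mid\cF]-M$. Joining $X$ to itself across the interval gives $D\ge-a_{\ell'}\ge-\ell'$, while $\E D\le1$ by \eqref{eq:flat}.

The Harris inequality \cite[Theorem 20.4]{LP} says that square integrable increasing functions of a Poisson process are nonnegatively correlated. Therefore
\[
Q_i:=\E[L\mid\cF,E_{i,j}]-\E[L\mid\cF]\ge0\qquad\text{for all }i .
\]
If $i$ is an integer nearest to $X$, we can go from $X$ to $i$ in one unit of time, follow the path provided by $E_{i,j}$, and return to $X$ in one unit of time. Each of the two connections has conditional mean at least $-a_1-1/8\ge-9/8$. So $Q_i\ge7-D$ for this $i$, and
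\[
\sum_{|i|\le w}\E Q_i\ge\E\big[(7-D)\one\{|X|\le w\}\big]\ge6-(7+\ell')\,\prob(|X|>w)\ge5 .
\]

Since $E_{i,j}$ is independent of $\cF$, we have $\operatorname{Cov}(L,\one_{E_{i,j}})=p\,\E Q_i$. Thus $S=\sum_{j=1}^{n-1}\sum_{|i|\le w}\one_{E_{i,j}}$ satisfies $\operatorname{Cov}(L,S)\ge5p(n-1)$. Finite range dependence gives $\operatorname{Var}S\le Cnw$, and \eqref{eq:elem} gives $\operatorname{Var}L\le Cb_N^2$. By the Cauchy--Schwarz inequality,
\[
b_N^2\ge\frac{cN}{w}\ge\frac{cN}{\sqrt{Nb_N}},
\]
that is, $b_N\ge cN^{1/5}$.

\section{Proof of Theorem~\ref{thm:main}(ii)}\label{sec:converse}

Suppose that $\prob(A_n)\ge p>0$ along a subsequence, and that $\Pi_n(n\,\cdot)/s_n\to\mathbb B$ conditionally on $A_n$. We work along this subsequence and write $w_r=\sqrt{r\sigma_r}$. We first show that $s_n$ is much smaller than $w_n$, and then that the geodesic is unlikely to be so straight. Proposition~\ref{prop:scale} is used throughout.

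\medskip\noindent\emph{Step 1: $s_n/w_n\to0$.} Let $N\ge2$ be an integer, $r=n/N$, and
\[
Q=\sum_{j=1}^N|\Pi_n(jr)-\Pi_n((j-1)r)|^2 .
\]
Let $G_j$ be the supremum of $L^\circ(x,(j-1)r;y,jr)$ over $x,y\in[-Nw_n,Nw_n]^d$. Since $w_n\le Nw_r$, inequality \eqref{eq:cover} and Lemma~\ref{lm:cut}(a) with $u=r$ give $\E e^{G_j/\sigma_r}\le CN^{4d}$. Hence $\E G_j^+\le C\sigma_r\log N$. By \eqref{eq:trans}, outside an event of probability $Ce^{-cN}$ we have
\[
Q\le2r\Big(L_n^-+\sum_{j=1}^NG_j^+\Big).
\]
The right side has mean at most $C(N^{-1}+N^{-\epsilon}\log N)w_n^2$. So $Q/w_n^2\to0$ in probability as $n\to\infty$ and then $N\to\infty$, and this remains true conditionally on $A_n$. In the same limit $Q/s_n^2$ tends conditionally to $d$, the quadratic variation of $\mathbb B$. Thus $s_n/w_n\to0$, and consequently
\begin{equation}\label{eq:tube}
\liminf_n\prob(\|\Pi_n\|_\infty\le\delta w_n)\ge p\qquad\text{for every }\delta>0 .
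\end{equation}

\medskip\noindent\emph{Step 2: $a_r\ge c\sigma_r$ for large $r$.} By Proposition~\ref{prop:scale}(c) and \eqref{eq:trans}, there are constants $R$ and $p'>0$ such that $\prob(L_m\ge2\sigma_m,\ \|\Pi_m\|_\infty<Rw_m)\ge p'$ for all $m\ge1$. Let $q$ and $k$ be large integers and $m=r/k$. Consider the points $x_i=2iRw_me_1$, $0\le i<q$, where $e_1$ is a unit vector. Call $x_i$ \emph{good} if some path from $x_i$ at time $r$ to $x_i$ at time $r+m$ has weight at least $2\sigma_m$ and stays at distance less than $Rw_m$ from $x_i$. These events are independent, so no point is good with probability at most $\alpha=(1-p')^q$.

Consider the best path in $\cH_{2r+m}$ which at times $r$ and $r+m$ is at the first good point, or at $0$ if there is none. Since $\E L_m^2\le C\sigma_m^2$, its mean weight gives
\[
0\ge\E L_{2r+m}\ge-2a_r-\frac{(2qR)^2}{k}\sigma_m+2(1-\alpha)\sigma_m-C\sqrt\alpha\,\sigma_m .
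\]
Choosing first $q$ and then $k$ large, we get $a_r\ge\sigma_m/2\ge\sigma_r/(2k)$.

\medskip\noindent\emph{Step 3: thin tubes.} Again let $r=n/N$, and put $w=2\delta w_n\le2\delta Nw_r$. On the event in \eqref{eq:tube} we have $L_n\le X_1+\cdots+X_N$, where the $X_j$ are independent copies of $L^w_r$. Lemma~\ref{lm:cut}(a) with $u=\eta r$ and Step 2 give, for large $n$,
\[
\E X_1\le-a_{r+2u}+2a_u+\frac{2dw^2}u\le\Big(-c+C\eta^\epsilon+\frac{8d\delta^2N^2}\eta\Big)\sigma_r .
\]
Fix a small $\eta$, and then take $\delta=\delta(N)\le1/(2N)$ small, so that $\E X_1\le-c\sigma_r/2$. Since $L_r\le L_r^w\le L_r^{w_r}$, we also have $\E X_1^2\le C\sigma_r^2$. Chebyshev's inequality, the bound $N\sigma_r\ge cN^{1/3}\beta_n$ and \eqref{eq:elem} now give
\[
\prob(\|\Pi_n\|_\infty\le\delta w_n)\le\frac CN+\prob\big(L_n\le-cN\sigma_r/4\big)\le\frac CN+e^{1-c'N^{1/3}} .
\]
For large $N$ this contradicts \eqref{eq:tube}, and the proof is complete.

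\end{document}
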